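\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\Cz}{\C(\!\{z\}\!)}
\newcommand{\pH}{{}^p\!H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Be}{\mathrm{Be}}
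\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Density and period theorems for holomorphic 1-forms]
{A density theorem and a period theorem for holomorphic 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the group generated by the Stokes automorphisms of a holomorphic
$1$-form on a projective manifold of any dimension. A single, arbitrarily thin
sector already generates the derived group of the identity component of the
Kr\"amer--Weissauer convolution group.

For forms defined over $\Qbar$, we deduce all algebraic and differential
relations among their exponential integrals, as well as a Torelli theorem.
\end{abstract}
\maketitle

\section{Introduction}
This paper develops a Galois theory for the Stokes structures that
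Kontsevich--Soibelman \cite{KoSo} and Shamoto \cite{Sh} attach to closed
$1$-forms, in the case of holomorphic forms on projective manifolds.
We pose two questions in \S\ref{Intro Q} and recall earlier work in
\S\ref{Intro Back}. The method is explained in \S\ref{Intro Idea}, and the
answers are stated in \S\ref{Intro Density} and \S\ref{Intro Period}.

\subsection{Stokes automorphisms and periods}\label{Intro Q}
Let $X$ be a connected complex projective manifold, and let $\alpha\neq0$ be a
holomorphic $1$-form on $X$. Let $A=V/\Lambda$ be the quotient of the Albanese
variety by the largest abelian subvariety on which $\alpha$ vanishes, and let
$a\colon X\to A$ be the natural map. On the covering $\widetilde X=X\times_AV$
we have $\alpha=\dd f$, where $f$ is a linear function on $V$. The group of
periods of $\alpha$ is $L=f(\Lambda)$.

Let $\omega(X,\alpha)$ be the local Betti cohomology, that is, the sum of the
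vanishing cohomologies along the components of the zero locus of $\alpha$. Each
component maps to a point of $A$, so this finite dimensional space is graded by
$A$. For a generic direction $d$, a vanishing cycle extends to a thimble over a
ray of direction $d$. Comparing two directions $d<d'<d+\pi$ gives a
\emph{Stokes automorphism}
\[
S=\mathrm{id}+\sum_{d<\arg f(\gamma)<d'}S_\gamma u^\gamma,
\qquad S_\gamma\in\mathrm{End}\,\omega(X,\alpha).
\]
Here $\gamma\in V$ runs through the differences of critical points, and the
symbol $u^\gamma$ stands for $e^{-f(\gamma)/z}$. The wall-crossing structure of
\cite[\S3]{KoSo} is built from such automorphisms. We construct them
independently in \S\ref{Stokes}.

The \emph{period matrix} of $(X,\alpha)$ is
\[
\Pi(z)=\Bigl(\int_{v_j}e^{-f/z}w_i\Bigr)_{i,j}.
\]
The $w_i$ form a basis of the hypercohomology of
$(\Omega_X^\bullet,\dd-\alpha/z)$ over the field $\Cz$ of convergent Laurent
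series. The $v_j$ are compact cycles forming a basis of $H_*(\widetilde X)$ over
the fraction field $\C(\Lambda)$ of $\C[\Lambda]$. We ask:
\begin{itemize}
\item[(a)] Which group do the Stokes automorphisms generate, and how much of
$(X,\alpha)$ do they remember?
\item[(b)] Which algebraic and differential equations does $\Pi$ satisfy?
\end{itemize}

\subsection{Background}\label{Intro Back}
For an exact form, the period matrix solves a linear differential equation in
$z$. Both questions then belong to differential Galois theory, where the density
theorem of Ramis \cite{MR} says that the local Galois group is generated by the
Stokes matrices, the exponential torus and the formal monodromy. The Stokes
structure remembers a perverse sheaf on the affine line \cite{KKP}. For the
form $\dd x-\dd x/x$, the period is a Gamma function, which solves a difference
equation. H\"older's theorem and its generalizations \cite{HS} rest on such
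equations.

Neither kind of equation is available for a holomorphic form, and $L$ is not
discrete once $\dim A\geq2$. Kontsevich--Soibelman \cite{KoSo} replace the
missing connection by an analytic wall-crossing structure. Shamoto \cite{Sh}
replaces it by a family of sectorial connections. For discrete period groups he
proves a Riemann--Hilbert correspondence at $z=0$, and a comparison theorem for
curves. Kapranov--Soibelman \cite{KaSo} study Stokes automorphisms under
convolution of perverse sheaves on the line, and point out that a theory
allowing dense singularities is missing. We know of no earlier answer to (a) or
(b) for holomorphic forms, even on curves.

Our answer involves a group from another subject. By Kr\"amer--Weissauer
\cite{KW}, perverse sheaves on $A$, modulo those of Euler characteristic zero,
form a Tannakian category under convolution. Let $G$ be the group attached to
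\[
P_X=\bigoplus_i\pH^i(Ra_*\C_X).
\]
It is reductive by the decomposition theorem \cite{BBD}. For a very general
$1$-form, Kr\"amer \cite{Kr2} constructed a microlocal fiber functor and a
diagonalizable subgroup of $G$ defined by the critical points. This subgroup
will play the role of the exponential torus.

\subsection{Main idea of our approach}\label{Intro Idea}
Thimbles are compatible with convolution, so $S$ is a point of $G$. By
Chevalley's theorem, density reduces to the study of a single vanishing cycle
whose line is preserved by $S$. Its thimbles in the directions $d$ and $d'$
span the same line over an arc of length greater than $\pi$. Such an arc is long
enough for a maximum principle, and a count in the manner of Siegel's lemma
shows that the line is defined over $\C(\Lambda)$. The reflexivity of Mellin
transforms, due to Schnell \cite{Sc} for simple objects, then shows that the
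thimble is a compact cycle. This cycle can be pushed into one fiber of $f$.
Artin vanishing on the Stein space $V$, used as in Bhatt--Schnell--Scholze
\cite{BSS}, forces it to come from a skyscraper sheaf.

For (b), we take the Borel transform of a relation among periods. The relation
splits along parallel rays, and so defines a subspace preserved by $S$. We never
need the convergence of the series $S$.

\subsection{The density theorem}\label{Intro Density}
The group $G$ acts on $\omega(X,\alpha)$. Let $T$ be the diagonalizable group
defined by the grading. Let $\St$ be the smallest algebraic subgroup of
$\mathrm{GL}(\omega(X,\alpha))$ over $\C$ of which $S$ is a point.

\begin{theorem}[Theorem \ref{density}]\label{Intro thm1}
For every $(X,\alpha)$ and all generic directions $d<d'<d+\pi$, we have
\[
G=\St\cdot T,\qquad \St=[G^\circ,G^\circ].
\]
\end{theorem}

The sector may be arbitrarily thin, and no formal monodromy is needed. The first
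equality holds for every perverse sheaf on $A$, so it also covers open subsets
of $X$ and relative cohomology. It implies that passing from perverse sheaves to
Stokes data is fully faithful (Corollary \ref{ff}). Over $\Qbar$, if $a$ is an
embedding and $\alpha$ has a zero, the Stokes data of one sector determine the
pair $(X,\alpha)$ (Corollary \ref{Torelli}).

\subsection{The period theorem}\label{Intro Period}
Set $F=\Cz(e^{-c/z}\mid c\in L)$.

\begin{theorem}[Theorems \ref{period} and \ref{differential}]\label{Intro thm2}
Suppose that $(X,\alpha)$ is defined over $\Qbar$, or that $X$ is arbitrary and
$\alpha$ lies outside a certain null set of $H^0(X,\Omega^1_X)$. Then, for all
$n\geq0$,
\[
\trdeg_FF(\Pi,\Pi',\dots,\Pi^{(n)})=\dim G+n\dim[G^\circ,G^\circ].
\]
\end{theorem}

For $n=0$ we prove more precisely that the algebraic relations among the periods
are the equations of a torsor under a form of $G$. This is an analogue of
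Grothendieck's period conjecture, with $G$ in place of the motivic group. The
functional period theorems of Nori and Ayoub \cite{Ay} (see also \cite{BT})
concern periods that satisfy a Gauss--Manin equation, and do not apply here.

For $n>0$ we obtain a theorem of H\"older type. For instance, if $X$ is a curve,
no non-zero period satisfies an algebraic differential equation
(Corollary \ref{Holder}). So the absence of a connection in $z$, which motivates
\cite{Sh}, cannot be repaired even by non-linear equations.

\subsection{Further directions}
We do not treat forms with poles. For them Theorem \ref{Intro thm1} must be
modified, since the Gamma function has only two Stokes rays. We do not know
whether Theorem \ref{Intro thm2} holds on the exceptional null set. Our
arguments neither use nor prove the comparison of isomorphisms conjecture
\cite[Conjecture 4.7.1]{KoSo}.

\subsection{Contents of the paper}
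In \S\ref{Prelim} we collect facts on Mellin transforms and on rings of series.
In \S\ref{Stokes} we construct $S$ and formulate the density theorem, which is
proved in \S\ref{Proof}. Periods and the Torelli theorem are treated in
\S\ref{Periods}. Appendix \ref{App} contains the rationality lemma.

\section{Preliminary}\label{Prelim}
\subsection{Perverse sheaves on abelian varieties}
Let $A=V/\Lambda$ be a complex abelian variety of dimension $g\geq1$, with
projection $\varpi\colon V\to A$. Fix a Hermitian norm on $V$. Let $\eta$ be a
holomorphic $1$-form on $A$ which is \emph{non-degenerate}: it vanishes on no
non-zero abelian subvariety. Let $f$ be the linear function with
$\dd f=\varpi^*\eta$, and set
\[
\xi_\theta=\re(e^{-\ii\theta}f)\qquad(\theta\in\R).
\]

Sheaves have complex coefficients. For a perverse sheaf $P$ on $A$, put
$\tP=\varpi^{-1}P$. We identify holomorphic covectors with their real parts, so
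that the microsupport $\MS(P)$ is a $\C^*$-conic Lagrangian subvariety of
$T^*A$. Set
\[
Z(P)=\{x\in A\mid(x,\eta)\in\MS(P)\},\qquad \tZ=\tZ(P)=\varpi^{-1}Z(P).
\]
The set $Z(P)$ is finite. Indeed, the Liouville form vanishes on $\MS(P)$, so
$\eta$ vanishes on $Z(P)$. A curve in $Z(P)$ would generate a non-zero abelian
subvariety on which $\eta$ vanishes.

We call $P$ \emph{negligible} if $\chi(A,P)=0$. The quotient of the category of
perverse sheaves by the negligible ones is Tannakian for the convolution $*$
(\cite[\S13]{KW}, \cite[\S1.b]{Kr2}). Its unit is the skyscraper sheaf
$\delta_0$, and the dual of $P$ is $[-1]^*\mathbb{D}P$.

Fix a finitely generated group $\Gamma$ with $\Lambda\subset\Gamma\subset V$.
\emph{From now on, all perverse sheaves satisfy $\tZ(P)\subset\Gamma$.} This
condition is stable under subquotients and duals. It is stable under
convolution, since $Z(P*Q)\subset Z(P)+Z(Q)$ by
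\cite[Propositions 5.4.1 and 5.4.4]{KaSc}. We obtain a Tannakian subcategory
$\mathsf{P}_\Gamma$ of the quotient. Let $\langle P\rangle$ denote the Tannakian
subcategory generated by $P$.

\subsection{The Mellin transform}
Let $u^\gamma\in\C[\Lambda]$ act on cohomology classes on $V$ by translation by
$\gamma$. Set
\[
C(P)=R\Gamma_c(V,\tP),\qquad M(P)=H^0(C(P)).
\]
We use the following known facts.
\begin{itemize}
\item The functor $R\Gamma_c(V,-)$ sends ${}^pD^{\geq0}$ to $D^{\geq0}$ (Artin
vanishing, \cite[Theorem 10.3.8]{KaSc}).
\item $C(P)$ is a perfect complex over $\C[\Lambda]$. Its fiber at a character
$\chi$ is $R\Gamma(A,P\otimes L_\chi)$, where $L_\chi$ is the corresponding
local system \cite[\S2]{BSS}.
\item The locus $\Sigma^k=\{\chi\mid H^k(A,P\otimes L_\chi)\neq0\}$ has
codimension at least $2|k|$. It is a finite union of translates of character
groups of quotients $A/B$ by abelian subvarieties
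\cite[Theorems 2.2 and 4.1]{Sc}.
\end{itemize}

\begin{lemma}[cf.\ {\cite[\S5]{Sc}}]\label{reflexive}
If $P$ has no non-zero negligible subobject, then $M(P)$ is a reflexive
$\C[\Lambda]$-module.
\end{lemma}
\begin{proof}
Suppose that $\Sigma^{-1}$ has a component of codimension two. It is the
translate by some $\chi$ of the character group of $A/B$, where $B$ is an
elliptic curve. Let $q\colon A\to A/B$ be the projection. Generic vanishing on
$A/B$ shows that $Q=\pH^{-1}Rq_*(P\otimes L_\chi)$ is non-zero. By
\cite[4.2.6.2]{BBD}, the negligible perverse sheaf $q^{-1}Q[1]$ embeds in
$P\otimes L_\chi$, a contradiction. Hence
$\operatorname{codim}\Sigma^{-k}\geq k+2$ for all $k\geq1$.

Let $\mathfrak p$ be a prime of height $h$. A minimal free complex for
$C(P)_{\mathfrak p}$ lies in degrees $\geq-k$, where $k=0$ or $h\geq k+2$. Its
local cohomology at $\mathfrak p$ therefore vanishes in degrees less than
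$\min(2,h)$. Since $C(P)\in D^{\geq0}$, the module $M(P)_{\mathfrak p}$ has
depth at least $\min(2,h)$. Thus $M(P)$ is reflexive.
\end{proof}

\subsection{A sheaf of rings on the circle}\label{ring}
A subset of $V$ is \emph{$\theta$-admissible} if it is contained in
\[
\{y\in V\mid\xi_\theta(y)\geq\varepsilon\|y\|-c\}
\]
for some $\varepsilon,c>0$. This is an open condition on $\theta$. For a
connected open subset $I$ of the circle of directions, let $\sA(I)$ be the ring
of formal series $b=\sum_{\gamma\in\Lambda}b_\gamma u^\gamma$ whose support is
$\theta$-admissible for all $\theta\in I$. This defines a sheaf $\sA$ with
injective restriction maps. It is a formal counterpart of the sheaf $\sA_\mu$ of
\cite{Sh}, with the support property imposed on each series instead of on the
lattice.

Set $\nu_\theta(b)=\min\{\xi_\theta(\gamma)\mid b_\gamma\neq0\}$. The terms
attaining the minimum form an element of $\C[\Lambda]$, the \emph{initial form}
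of $b$. Initial forms are multiplicative, so the stalk $\sA_\theta$ is a domain
and $\nu_\theta$ is a valuation.

\begin{lemma}\label{flat}
The ring $\sA_\theta$ is flat over $\C[\Lambda]$.
\end{lemma}
\begin{proof}
It is the filtered union of the rings
$\C[\![\sigma\cap\Lambda]\!]\otimes_{\C[\sigma\cap\Lambda]}\C[\Lambda]$, where
$\sigma$ runs through the rational polyhedral cones of full dimension with
$\xi_\theta>0$ on $\sigma\setminus\{0\}$. The completion of the Noetherian ring
$\C[\sigma\cap\Lambda]$ is flat over it.
\end{proof}

We call a function $\nu$ on an open arc, or on the circle, \emph{locally
concave} or \emph{linear} if its extension $re^{\ii\theta}\mapsto r\nu(\theta)$
is so. For $0\neq b\in\sA(I)$, the function $\theta\mapsto\nu_\theta(b)$ is
locally a minimum of finitely many linear functions, hence locally concave.

\begin{lemma}\label{concave}
Let $\nu$ be locally concave.
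\begin{enumerate}
\item If its domain contains $[\theta,\theta+\pi]$, then
$\nu(\theta)+\nu(\theta+\pi)\leq0$.
\item If $\nu$ is defined on the whole circle and is linear on an arc of length
greater than $\pi$, then $\nu$ is linear.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the extension is concave on a closed half-plane and vanishes at $0$. In
(2), it is concave on $\C$, hence superadditive. We may assume that it vanishes
on the arc. Every vector is a sum of two vectors with directions in the arc, so
$\nu\geq0$. Now (1) gives $\nu=0$.
\end{proof}

\section{The Stokes group}\label{Stokes}
\subsection{The Betti sheaf}
For $W\subset V$ closed and $U\subset V$ open, write
$H^k_W(U)=H^k_{W\cap U}(U,\tP)$. Let $H^k_\theta$ be the inductive limit of the
groups $H^k_W(V)$ over the closed $\theta$-admissible sets $W$. Let
$\sL=\sL(P)$ be the sheaf associated with $I\mapsto\varinjlim H^0_W(V)$, where
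$W$ is admissible for all $\theta\in I$. Its stalks are the groups $H^0_\theta$.
It is an $\sA$-module, because we can form locally finite sums of translates in
the pull-back of a flabby resolution of $P$.

\begin{lemma}\label{base change}
We have $\sA_\theta\otimes_{\C[\Lambda]}H^k(C(P))\simeq H^k_\theta$. In
particular, $\sL=\sA\otimes_{\C[\Lambda]}M(P)$.
\end{lemma}
\begin{proof}
Choose a finite triangulation of $A$ adapted to $P$. If $U$ is the open star of
a simplex, then $R\Gamma(U,P)$ has finite dimensional cohomology. So the
sections of the resolution over $\varpi^{-1}U$ with bounded support compute
$\C[\Lambda]\otimes R\Gamma(U,P)$, and those with admissible support compute
$\sA_\theta\otimes R\Gamma(U,P)$. We conclude by Mayer--Vietoris and
Lemma \ref{flat}.
\end{proof}

For $x\in\sL_\theta$, let $\nu_\theta(x)$ be the supremum of those $t$ for which
$x$ restricts to zero in $\varinjlim_WH^0_W(\{\xi_\theta<t\})$.

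\subsection{Thimbles}
A direction $d$ is \emph{generic} if $\R e^{\ii d}\cap f(\Gamma)=\{0\}$. This
excludes countably many directions. Put
$\II_d=\{\theta\mid|\theta-d|<\pi/2\}$. For $y\in V$, set
\[
N_{y,d}=f^{-1}(f(y)+\R e^{\ii d}),\qquad
N^+_{y,d}=f^{-1}(f(y)+\R_{\geq0}e^{\ii d}).
\]
For $y\in\tZ$, let
\[
\Phi_{y,\theta}=\bigl(R\Gamma_{\{\xi_\theta\geq\xi_\theta(y)\}}\tP\bigr)_y .
\]
This is the stalk of the perverse sheaf of vanishing cycles of $f$ at an
isolated point. Hence it is a finite dimensional space in degree zero, and it is
exact in $P$ \cite[Corollary 10.3.13]{KaSc}. By the Milnor--L\^e fibration,
\begin{equation}\label{Milnor}
\bigl(R\Gamma_{N^+_{y,d}}\tP\bigr)_y\xrightarrow{\ \sim\ }\Phi_{y,\theta}
\qquad(\theta\in\II_d).
\end{equation}

\begin{lemma}\label{Morse}
Let $\theta\in\II_d$. There is a cofinal family of closed $\theta$-admissible
sets $W$ with $\partial W\cap\tZ=\emptyset$ and the following property. If $N$
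is $V$ or any $N_{y,d}$, then $\dd\xi_\theta\notin\MS(R\Gamma_{W\cap N}\tP)$ at
every point outside $\tZ$.
\end{lemma}
\begin{proof}
Take small disjoint balls of equal radius around the points of $\tZ$. Choose a
smooth $\Lambda$-equivariant map $h\colon V\to V$ which is constant on each
ball, and put $\rho=(1+\|h\|^2)^{1/2}$. Both $\rho-\|\cdot\|$ and $\dd\rho$ are
bounded. There is $\varepsilon_1>0$ such that, at every point outside $\tZ$,
\begin{equation}\label{cone}
\re(\tau\,\dd f)+r\,\dd\rho\notin\MS(\tP)\cup\{0\}
\qquad(\tau\in\C^*,\ r\in\R,\ |r|\leq\varepsilon_1|\tau|).
\end{equation}
Inside the balls this holds because $\dd\rho=0$. Outside them it holds by the
compactness of $A$.

Let $0<\varepsilon\leq\varepsilon_1\cos(\theta-d)$ and
$W=\{\xi_\theta-\varepsilon\rho\geq-c\}$, with $c$ chosen so that $\partial W$
misses $\tZ$. These sets are cofinal. Consider the covectors
\[
\lambda_0\,\dd\xi_\theta+\lambda_1\,\dd(\xi_\theta-\varepsilon\rho)
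+\lambda_2\,\dd\xi_{d+\pi/2}\qquad(\lambda_0,\lambda_1\geq0,\ \lambda_2\in\R).
\]
Such a covector equals $\re(\tau\,\dd f)-\lambda_1\varepsilon\,\dd\rho$ with
$|\tau|\geq(\lambda_0+\lambda_1)\cos(\theta-d)$. So \eqref{cone} applies to it
unless all $\lambda_i$ vanish. The covectors with $\lambda_0=0$ contain
$\MS(\C_{W\cap N})$. Hence \cite[Proposition 5.4.14]{KaSc} gives, outside $\tZ$,
\[
\MS(R\Gamma_{W\cap N}\tP)\subset\MS(\tP)-\MS(\C_{W\cap N}).
\]
The case $\lambda_0=1$ shows that $\dd\xi_\theta$ is not in the right hand side.
\end{proof}

Let $d$ be generic and let $W$ be as in the lemma. The function $\xi_\theta$ is
proper and bounded below on $W$. By the microlocal Morse lemma
\cite[Corollary 5.4.19]{KaSc}, the complex
$R\Gamma_{W\cap N}(\{\xi_\theta<t\},\tP)$ is zero for $t\ll0$ and changes only
when $t$ crosses the discrete set $\xi_\theta(\tZ\cap W\cap N)$. There it is
extended by the stalks of $R\Gamma_{N\cap\{\xi_\theta\geq t\}}\tP$ at the points
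of $\tZ\cap W\cap N$ on that level.

Take $N=N_{y,d}$ with $y\in\tZ$. By genericity, $f=f(y)$ on $\tZ\cap N$.
Together with \eqref{Milnor}, this gives
\begin{gather}
H^k_{W\cap N_{y,d}}(\{\xi_\theta<\xi_\theta(y)\})=0\quad\text{for all }k,
\label{behind}\\
H^0_{W\cap N^+_{y,d}}(V)\xrightarrow{\ \sim\ }
\bigoplus_{y'\in\tZ\cap W,\ f(y')=f(y)}\Phi_{y',\theta}.\label{ray}
\end{gather}

\begin{definition}
For $e\in\Phi_{y,\theta}$, the \emph{thimble} $\Delta_d(e)$ is the class which
corresponds to $e$ under \eqref{ray}, for any such $W$ containing $y$.
\end{definition}

The map \eqref{ray} takes germs, so these classes are compatible as $W$ grows.
For subsets of $N^+_{y,d}$, admissibility is the same for all $\theta\in\II_d$.
Hence $\Delta_d(e)\in\sL(\II_d)$. Thimbles commute with morphisms of perverse
sheaves and with translations by $\Lambda$.

\begin{proposition}\label{expansion}
Let $d$ be generic and $\theta\in\II_d$. Then $H^k_\theta=0$ for $k\neq0$. Every
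$x\in\sL_\theta$ has a unique expansion
\[
x=\sum_{y\in\tZ}\Delta_d(x_y),\qquad x_y\in\Phi_{y,\theta},
\]
where $\{y\mid x_y\neq0\}$ is $\theta$-admissible. We have
$\nu_\theta(x)=\min\{\xi_\theta(y)\mid x_y\neq0\}$. If $x$ is represented by a
class supported in $\{\xi_\theta\geq t\}$, then its germs on the level
$\xi_\theta=t$ are the coefficients $x_y$ on that level.
\end{proposition}
\begin{proof}
Apply the discussion above with $N=V$. The groups $H^k_W(\{\xi_\theta<t\})$
vanish for $k\neq0$. For $k=0$ they form a surjective projective system, whose
graded pieces are the $\Phi_{y,\theta}$ with $y\in\tZ\cap W$. By the
Mittag-Leffler condition, $H^k_W(V)$ is the projective limit. The thimbles lift
the graded pieces, so $H^0_W(V)$ is the product of the spaces
$\Delta_d(\Phi_{y,\theta})$. Now pass to the limit over $W$.
\end{proof}

Thus $\sL_{|\II_d}$ is a free $\sA$-module with a basis of thimbles. Its rank is
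$\chi(A,P)$ by Lemma \ref{base change}. In particular, $P$ is negligible exactly
when all $\Phi_{y,\theta}$ vanish, and then all the groups above vanish.
Moreover, $\theta\mapsto\nu_\theta(x)$ is locally concave for a non-zero section
$x$ of $\sL$ over a connected open set.

The sets $W\cap\{\xi_\theta<t\}$ are cofinal among the bounded subsets of
$\{\xi_\theta<t\}$. So the exact sequence of local cohomology shows, for
$v\in M(P)$,
\begin{equation}\label{support}
\nu_\theta(v)\geq t\iff
v\text{ comes from a class with compact support in }\{\xi_\theta\geq t\}.
\end{equation}

\subsection{Tensor structure}
Fix generic directions $d<d'<d+\pi$, and put $\theta_0=(d+d')/2$. For
$x\in Z(P)$, translations identify the spaces $\Phi_{y,\theta_0}$ with
$\varpi(y)=x$. We call the resulting space $\Phi_x$, and write $e_y$ for the
copy at $y$ of $e\in\Phi_x$. Set
\[
\omega(P)=\bigoplus_{x\in Z(P)}\Phi_x .
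\]
This is a faithful exact functor from $\mathsf P_\Gamma$ to vector spaces graded
by $\Gamma/\Lambda$. By proper base change, $\omega(P_X)=\omega(X,\alpha)$.

Let $\sB=\C[\Gamma]\otimes_{\C[\Lambda]}\sA_{\theta_0}$. It is a ring of series
with exponents in $\Gamma$, and a domain by the argument of \S\ref{ring}.
Proposition \ref{expansion} gives an isomorphism
\[
\Theta_d\colon\sB\otimes_\C\omega(P)\longrightarrow
\sB\otimes_{\C[\Lambda]}M(P),\qquad e\longmapsto u^{-y}\Delta_d(e_y),
\]
and likewise $\Theta_{d'}$. The K\"unneth isomorphism
$C(P)\otimes^L_{\C[\Lambda]}C(Q)\simeq C(P*Q)$ induces
$\sL(P)\otimes_\sA\sL(Q)\simeq\sL(P*Q)$, which we write as
$x\otimes x'\mapsto x*x'$. So the target of $\Theta_d$ is a tensor functor.

\begin{proposition}\label{tensor}
The functor $\omega$ has a tensor structure, compatible with the grading, for
which both $\Theta_d$ and $\Theta_{d'}$ are isomorphisms of tensor functors.
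\end{proposition}
\begin{proof}
For compactly supported classes, $*$ is the exterior product followed by the
direct image under addition. Supports add, so \eqref{support} gives
\[
\nu_\theta(x*x')\geq\nu_\theta(x)+\nu_\theta(x').
\]
This extends to all classes by continuity, since $M(P)$ has dense image in the
free module $\sL_\theta$ of finite rank.

Let $x=\Delta_d(e_y)$ and $x'=\Delta_d(e'_{y'})$. A point $y''$ occurring in the
expansion of $x*x'$ satisfies $\xi_\theta(y''-y-y')\geq0$ for all
$\theta\in\II_d$. Hence $f(y''-y-y')\in\R_{\geq0}e^{\ii d}$, and
$f(y'')=f(y+y')$ by genericity. So all coefficients of $x*x'$ are germs on the
lowest level.

To compute them, put $\xi=\xi_{\theta_0}$, $t=\xi(y)$ and $t'=\xi(y')$. Modulo
terms of higher valuation, replace $x$ and $x'$ by classes $v$ and $v'$ with
compact supports in $\{\xi\geq t\}$ and $\{\xi\geq t'\}$. Their only non-zero
germs on the boundary are $e_y$ and $e'_{y'}$. Consider the local cohomology of
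$\tP\boxtimes\widetilde Q$ along the half-space $\{\xi(p)+\xi(p')\geq t+t'\}$,
restricted to its boundary. It is supported on the discrete set
$\tZ(P)\times\tZ(Q)$, and the germ of $v\boxtimes v'$ vanishes except at
$(y,y')$. By proper base change, the germ of $v*v'$ vanishes except at $y+y'$,
where it depends only on $e$ and $e'$. Call it $(e\cdot e')_{y+y'}$.

We have shown $\Theta_d(e)*\Theta_d(e')=\Theta_d(e\cdot e')$. The same holds for
$d'$, with the same product. Hence the map
$\omega(P)\otimes\omega(Q)\to\omega(P*Q)$ is bijective and compatible with the
constraints, because this is so after tensoring with $\sB$.
\end{proof}

\subsection{The density theorem}
Let $G(P)\subset\mathrm{GL}(\omega(P))$ be the Tannaka group of
$\langle P\rangle$ for the fiber functor $\omega$. Let $T(P)\subset G(P)$ be the
image of $\Hom(\Gamma/\Lambda,\C^*)$, acting through the grading.

\begin{definition}
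The \emph{Stokes automorphism} is
\[
S=\Theta_{d'}^{-1}\Theta_d=\sum_{\gamma\in\Gamma}S_\gamma u^\gamma
\in G(P)(\sB).
\]
The \emph{Stokes group} $\St(P)$ is the smallest closed subgroup of $G(P)$ whose
$\sB$-points contain $S$.
\end{definition}

The map $S_\gamma$ has degree $\varpi(\gamma)$ and is characterized by
\begin{equation}\label{Sgamma}
\Delta_d(e_y)=\sum_\gamma\Delta_{d'}\bigl((S_\gamma e)_{y+\gamma}\bigr).
\end{equation}
By Proposition \ref{expansion} we have $S_0=\mathrm{id}$, and the other terms
satisfy $d<\arg f(\gamma)<d'$. For $Q\in\langle P\rangle$, a subspace of
$\omega(Q)$ is stable under $\St(P)$ exactly when it is stable under all
$S_\gamma$.

\begin{theorem}\label{density}
Let $P$ be a perverse sheaf, and put $G=G(P)$.
\begin{enumerate}
\item We have $G=\St(P)\cdot T(P)$.
\item The group $\St(P)$ is connected. It is the common kernel of the characters
of $G$, and these correspond to the skyscraper sheaves
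$\delta_x\in\langle P\rangle$.
\item If $P$ is semisimple, then $\St(P)=[G^\circ,G^\circ]$.
\end{enumerate}
\end{theorem}

We prove this in \S\ref{Proof}. Part (2) includes the description of $G/G^\circ$
due to Weissauer \cite{We}; see also \cite{Kr2}.

\begin{corollary}\label{ff}
The graded subspaces of $\omega(P)$ stable under all $S_\gamma$ are exactly the
spaces $\omega(P')$ with $P'\subset P$. The graded linear maps
$\omega(P)\to\omega(Q)$ commuting with all $S_\gamma$ are exactly the morphisms
in $\mathsf P_\Gamma$. If $P$ is simple and is not a skyscraper sheaf, then $S$
fixes no non-zero vector of $\omega(P)$, however small $d'-d$ is.
\end{corollary}
\begin{proof}
Apply (1) to $P$ and to $P\oplus Q$. For the last claim, the invariants of the
normal subgroup $\St(P)$ form a subobject, which is a sum of skyscraper sheaves
by (2).
\end{proof}

\section{A proof of Theorem \ref{density}}\label{Proof}
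The main step is the following statement.

\begin{proposition}\label{line}
Assume that $P$ has no non-zero negligible subobject. Let $0\neq e\in\Phi_x$ be
such that $S_\gamma e\in\C e$ for all $\gamma$. Then $\C e=\omega(\delta_x)$ for
a subobject $\delta_x\subset P$.
\end{proposition}

We prove it in the next two subsections. Put $M=M(P)$.

\subsection{A stable line contains a compact cycle}\label{step1}
Choose a lift $y_0$ of $x$, and put $\Delta=\Delta_d(e_{y_0})$ and
$\Delta'=\Delta_{d'}(e_{y_0})$. For reasons of degree, $S_\gamma e=0$ unless
$\gamma\in\Lambda$. So $\Delta=\sigma\Delta'$, where
$\sigma\in\sA(\II_d\cap\II_{d'})$ satisfies $\nu_\theta(\sigma)=0$ for all
$\theta\in\II_d\cap\II_{d'}$.

Each $\lambda\in M^*=\Hom(M,\C[\Lambda])$ extends to a morphism $\sL\to\sA$. If
$\lambda(\Delta)\neq0$, then Lemma \ref{rational} gives
\[
\frac{\lambda'(\Delta)}{\lambda(\Delta)}
=\frac{\lambda'(\Delta')}{\lambda(\Delta')}\in\C(\Lambda)
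\qquad(\lambda'\in M^*).
\]
Hence the line spanned by $\Delta$ over the fraction field of $\sA_{\theta_0}$
is defined over $\C(\Lambda)$. By Lemma \ref{reflexive}, its intersection with
$M$ is reflexive of rank one. It is therefore free, since $\C[\Lambda]$ is
factorial. Let $v$ be a generator. As $\Delta$ and $\Delta'$ belong to bases of
thimbles, we can write
\[
v=b\Delta=b'\Delta',\qquad b\in\sA(\II_d),\quad b'\in\sA(\II_{d'}).
\]

We claim that $b$ is a unit in $\sA_\theta$ for every $\theta\in\II_d$. Since
$M=M^{**}$ and $v$ is a generator, the elements $\lambda(v)$ have no common
prime factor. By prime avoidance, there are coprime elements $p=\lambda(v)\neq0$
and $p'=\lambda'(v)$. The relations between $p$ and $p'$ are generated by the
Koszul relation, and by Lemma \ref{flat} this remains true over $\sA_\theta$.
Now $p'\lambda(\Delta)=p\lambda'(\Delta)$, so $\lambda(\Delta)\in p\sA_\theta$.
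As $p=b\lambda(\Delta)$, the claim follows. The same argument applies to $b'$.

Both $\nu_\theta(b)$ and $-\nu_\theta(b)=\nu_\theta(b^{-1})$ are locally
concave, so they are linear, and likewise for $b'$. Thus $\nu_\theta(v)$ is
linear on $\II_d\cup\II_{d'}$. This arc has length greater than $\pi$, and $v$
is a global section of $\sL$. By Lemma \ref{concave}(2), $\nu_\theta(v)$ is
linear on the whole circle. It is locally a minimum of finitely many functions
$\xi_\theta(y)$ with $y\in\tZ$. So there is $y\in\tZ$ with
\begin{equation}\label{linear}
\nu_\theta(v)=\xi_\theta(y)\qquad\text{for all }\theta.
\end{equation}

\subsection{The cycle comes from a skyscraper sheaf}
For a closed set $Y\subset V$, put $M_Y=H^0_c(V,R\Gamma_Y\tP)$. We have exact
Mayer--Vietoris sequences
\[
M_{Y\cap Y'}\longrightarrow M_Y\oplus M_{Y'}\longrightarrow M_{Y\cup Y'}.
\]
Let $N=N_{y,d}$. Apply \eqref{support} and \eqref{linear} with
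$\theta=d\pm\pi/2$. They show that $v$ comes from each of the two closed
half-spaces bounded by $N$. Hence $v$ comes from some $v_N\in M_N$.

By \eqref{behind} with $\theta=d$, the class $v_N$ comes from $M_{N^+_{y,d}}$.
The direction $d+\pi$ is also generic, so $v_N$ comes from $M_{N^+_{y,d+\pi}}$
as well. These two sets have union $N$, and their intersection is the complex
hyperplane $H=f^{-1}(f(y))$. Hence $v$ comes from $M_H$.

The complex $R\Gamma_H\tP$ lies in ${}^pD^{\geq0}$. Its perverse cohomology
$\mathcal K$ in degree zero is the largest subobject of $\tP$ supported in $H$.
Artin vanishing gives $M_H=H^0_c(V,\mathcal K)$. Since $\mathcal K$ is supported
in $H$, the covector $\dd f$ belongs to $\MS(\mathcal K)\subset\MS(\tP)$ at
every point of its support. So this support lies in the discrete set $\tZ$.

It follows that $v$ comes from $M(P_0)$, where $P_0\subset P$ is the largest
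subobject with finite support. From $v=b\Delta$ and the uniqueness of
expansions, we get $e\in\omega(P_0)$. This proves Proposition \ref{line}. \qed

\subsection{End of the proof}
Write $\St=\St(P)$ and $T=T(P)$. For $t\in\Hom(\Gamma/\Lambda,\C^*)$, the
element $tSt^{-1}$ is the image of $S$ under the automorphism
$u^\gamma\mapsto t(\gamma)u^\gamma$ of the $\C$-algebra $\sB$. Hence $T$
normalizes $\St$, and $\St\cdot T$ is a closed subgroup of $G$.

By Chevalley's theorem, $\St\cdot T$ is the stabilizer of a line in $\omega(Q)$
for some $Q\in\langle P\rangle$. We may divide $Q$ by its largest negligible
subobject. The line is homogeneous and stable under all $S_\gamma$. By
Proposition \ref{line} it comes from a subobject, so its stabilizer is $G$. This
proves (1).

The element $S$ has entries in the domain
$\C\oplus\{b\in\sB\mid\nu_{\theta_0}(b)>0\}$, and the projection to $\C$ sends
it to the identity. So $S$ is a point of $\St^\circ$, and $\St$ is connected. By
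Proposition \ref{line}, an object of rank one is isomorphic in
$\mathsf P_\Gamma$ to a skyscraper sheaf, on which $S$ is the identity.
Conversely, $G/\St$ is diagonalizable by (1), so its characters separate points.
This proves (2).

Let $\Lambda'=\Gamma\cap\Q\Lambda$, and let $q\colon A\to V/\Lambda'$ be the
isogeny. The pull-back of $q_*P$ to $V$ is a sum of translates of $\tP$ indexed
by $\Lambda'/\Lambda$. Hence $\omega(q_*P)=\omega(P)$, with the same $S$ and
with the coarser grading by the torsion-free group $\Gamma/\Lambda'$. By (1) and
(2), $G(q_*P)=\St\cdot T^\circ=G^\circ$, and $\St$ is the common kernel of the
characters of $G^\circ$. If $P$ is semisimple, then $G^\circ$ is reductive and
this kernel is $[G^\circ,G^\circ]$. This proves (3). \qed

\section{Relations among periods}\label{Periods}
\subsection{Setting}
A function of $z$ sees a critical point only through its critical value. We
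therefore make the following assumption in this section.

\begin{assumption}\label{Assume}
The function $f$ is injective on $\Gamma$.
\end{assumption}

We use W\"ustholz's analytic subgroup theorem \cite{Wu} in the following form
\cite[Chapter 6]{HW}. If an abelian variety and a holomorphic $1$-form on it are
defined over $\Qbar$, and if the form kills a logarithm $y$ of an algebraic
point, then $y$ lies in the Lie algebra of an abelian subvariety on which the
form vanishes.

\begin{lemma}\label{holds}
Let $\Gamma$ be generated by $\Lambda$ and $\tZ(P)$. Assumption \ref{Assume}
holds if $A$, $\eta$ and the points of $Z(P)$ are defined over $\Qbar$. For
arbitrary $A$ and $P$, it holds for all $\eta$ outside a null set.
\end{lemma}
\begin{proof}
The first claim follows from W\"ustholz's theorem, since $\eta$ is
non-degenerate. For the second, the projection $\MS(P)\to H^0(A,\Omega^1_A)$ is
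finite and \'etale over a dense Zariski open set. Locally on this set, the
points of $\tZ(P)$ are holomorphic functions $y_i(\eta)$. They satisfy
$\langle\eta,\dd y_i\rangle=0$, because the Liouville form vanishes on $\MS(P)$.
Let $y(\eta)$ be one of the countably many integral combinations of the
$y_i(\eta)$ and of lattice vectors. The function $\langle\eta,y(\eta)\rangle$
has differential $y(\eta)$. So its zero set is null unless $y(\eta)$ vanishes
identically.
\end{proof}

Suppose that $(X,\alpha)$ is defined over $\Qbar$, and normalize $a$ at an
algebraic point. Then $Z(P_X)$ lies in the image of the zero locus of $\alpha$,
which is a finite set of algebraic points. So the assumption holds in both cases
of Theorem \ref{Intro thm2}.

\subsection{De Rham and Betti objects}
Put $s=1/z$. Let $\mathcal M$ be the regular holonomic $\mathscr D_A$-module
with $P=R\mathcal{H}om_{\mathscr D}(\mathcal M,\sO)[g]$. Set
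\[
E(P)=\mathbb H^g\bigl(A,(\Omega_A^\bullet\otimes\mathcal M\otimes\C[s],\
\nabla-s\eta)\bigr).
\]
The hypercohomology of this complex is the derived restriction to a line of the
Fourier--Mukai transform of $\mathcal M$. It is therefore finitely generated
over $\C[s]$ \cite[\S3]{Sc}. We put
\[
H_\dR(P)=\Cz\otimes_{\C[s]}E(P),\qquad
H_\Be(P)=\C(\Lambda)\otimes_{\C[\Lambda]}M(P).
\]
Evaluating solutions on a class $w\in E(P)$ gives a morphism
\begin{equation}\label{w}
\tP\longrightarrow(\Omega_V^\bullet\otimes\C[s],\ \dd-s\,\dd f)[2g].
\end{equation}
For $v\in M(P)$, multiply the image of $v$ by $e^{-sf}$ and integrate over $V$.
The result is the \emph{period} $\langle w,v\rangle$, an entire function of $s$.
It satisfies $\langle w,u^\gamma v\rangle=e^{-sf(\gamma)}\langle w,v\rangle$.

For each $s$, this is the Verdier duality pairing for $P$ twisted by the
character $e^{-sf}$ of $\Lambda$. These characters are Zariski dense by
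Assumption \ref{Assume}, so base change holds on both sides for generic $s$. The
substitution $u^\gamma=e^{-f(\gamma)/z}$ embeds $\Cz\otimes_\C\C(\Lambda)$ into
the field of germs of meromorphic functions on punctured discs around $z=0$. Its
fraction field is $F$. Hence the pairing between $H_\dR(P)$ and $H_\Be(P)$ has
an invertible matrix $\Pi$.

Verdier duality is compatible with K\"unneth isomorphisms and with proper direct
images. So $H_\Be$ and the dual of $H_\dR$ are fiber functors on
$\mathsf P_\Gamma$, and the periods give a tensor isomorphism between them. For
$P=P_X$ we recover the matrix $\Pi$ of \S\ref{Intro Q}.

\subsection{Borel transforms}
Let $t$ be the coordinate on the target of $f$. By the relative Poincar\'e
lemma, the complex $(\Omega_V^\bullet\otimes\C[s],\dd-s\,\dd f)$ is
quasi-isomorphic to the inverse image of
$\partial_t-s\colon\sO_\C\otimes\C[s]\to\sO_\C\otimes\C[s]$. This map is
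injective, and $s^k\varphi\mapsto\partial_t^k\varphi$ identifies its cokernel
with $\sO_\C$. So \eqref{w} is a morphism $\tP\to f^!\sO_\C[1]$. If $Y\subset V$
is closed and $f$ is proper on $Y$, we obtain
\[
w_*\colon H^0_Y(V)\longrightarrow
H^1_{f(Y)}(\C,\sO_\C)=\sO(\C\setminus f(Y))/\sO(\C).
\]
In the limit this gives a map, compatible with translations,
\[
w_*\colon\sL_{\theta_0}\longrightarrow\mathscr H
=\varinjlim_{r\to-\infty}\sO(\{\re(e^{-\ii\theta_0}t)<r\})/\sO(\C).
\]

Let $h=\sum_{n\geq1}h_nz^n$ be convergent, and let $\beta$ be holomorphic on a
simply connected domain $U\subset\C$. Put
\[
(h\star\beta)(t)=\int_{t_1}^t\sum_{n\geq1}h_n
\frac{(t-\tau)^{n-1}}{(n-1)!}\,\beta(\tau)\,\dd\tau .
\]
The kernel is entire. So this defines an operator on $\sO(U)/\sO(\C)$ which does
not depend on $t_1\in U$ and which commutes with restrictions and translations.
Fix $w_i\in E(P)$ forming a basis of $H_\dR(P)$. For $w=\sum h^{(i)}w_i$ with
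$h^{(i)}\in z\C\{z\}$, we set $w_*=\sum h^{(i)}\star(w_i)_*$.

\begin{lemma}\label{Borel}
For such $w$ and for $v\in M(P)$, we have $\langle w,v\rangle=0$ if and only if
$w_*v=0$ in $\mathscr H$.
\end{lemma}
\begin{proof}
For $\varphi$ holomorphic and of exponential type for large $|s|$, put
\[
(\mathcal B\varphi)(t)=\int_{s_0}^{\infty e^{-\ii\theta_0}}
\varphi(s)e^{st}\,\dd s\in\mathscr H .
\]
The lemma follows from three facts.

First, $\mathcal B$ is injective. Rotating the ray continues $\mathcal B\varphi$
around $t=\infty$, with variation $\pm\oint\varphi(s)e^{st}\dd s$. If
$\mathcal B\varphi$ is entire, the variation vanishes, so $\varphi$ is entire.
Taking $s_0=0$, we then get an entire function which tends to zero at infinity.
Hence $\varphi=0$.

Second, $\mathcal B(h\varphi)=h\star\mathcal B\varphi$. Indeed,
\[
h\star e^{st}=h(1/s)e^{st}-e^{st_1}\sum_{k\geq0}\frac{(t-t_1)^k}{k!}
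\sum_{n>k}h_ns^{k-n}.
\]
The double sum is entire in $t$. It is bounded for large $|s|$, locally
uniformly in $t$. So the last term contributes an entire function.

Third, $\mathcal B\langle w_i,v\rangle=c_0(w_i)_*v$ for a universal constant
$c_0\neq0$. To see this, integrate the image of $v$ under \eqref{w} along the
fibers of $f$. We get a class represented by a compactly supported form
$\sum_ks^k\psi_k\,\dd t\wedge\dd\bar t$. Up to a universal constant, $(w_i)_*v$
is represented by the function $\beta$ which vanishes at infinity and satisfies
$\partial_{\bar t}\beta=\sum_k\partial_t^k\psi_k$. Integration by parts and
Stokes' formula give $\langle w_i,v\rangle=\pm\oint e^{-st}\beta(t)\dd t$, over
a large circle. Now apply $\mathcal B$ with $s_0=0$, and use Cauchy's formula.
\end{proof}

\begin{lemma}\label{split}
Let $w$ be as above, and let $x=\sum_y\Delta_d(x_y)\in\sL_{\theta_0}$. Then
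$w_*x=0$ if and only if $w_*\Delta_d(x_y)=0$ for all $y$. The same holds for
$d'$.
\end{lemma}
\begin{proof}
Consider the rays $R_y=f(y)+\R_{\geq0}e^{\ii d}$ with $x_y\neq0$. They are
disjoint by genericity and Assumption \ref{Assume}, and they form a locally
finite family by admissibility. The complement of any subfamily is connected and
simply connected. Hence $w_*x$ is represented by a function $\beta$ holomorphic
off all the rays, and $w_*\Delta_d(x_y)$ by a function $\beta_y$ holomorphic off
$R_y$. The class $x-\Delta_d(x_y)$ is supported over the other rays, so
$\beta-\beta_y$ extends across $R_y$. Therefore $\beta$ is entire exactly when
every $\beta_y$ is entire.
\end{proof}

\subsection{Algebraic relations}
Let $\mathcal T$ be the $F$-scheme of tensor isomorphisms between our two fiber
functors on $\langle P\rangle$. It is a torsor under a form of $G(P)$
\cite[Theorem 3.2]{DM}. Part (1) below has the shape of the theorem of
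Huber--W\"ustholz on $1$-periods \cite{HW}.

\begin{theorem}\label{period}
Under Assumption \ref{Assume}, the following hold for every perverse sheaf $P$.
\begin{enumerate}
\item If $w\in H_\dR(P)$ and $v\in H_\Be(P)$ satisfy $\langle w,v\rangle=0$,
then there is a subobject $P'\subset P$ such that $v\in H_\Be(P')$ and $w$
restricts to zero in $H_\dR(P')$.
\item Evaluation at the periods is injective on $\sO(\mathcal T)$. In
particular, $F(\Pi)$ is the function field of $\mathcal T$, and
$\trdeg_FF(\Pi)=\dim G(P)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) After rescaling, $v$ comes from $M(P)$ and $w$ has coefficients in
$z\C\{z\}$. Define a graded subspace of $\omega(P)$ by
\[
K_d=\bigoplus_{x\in Z(P)}\{e\in\Phi_x\mid w_*\Delta_d(e_y)=0\},
\]
where $y$ is any lift of $x$. Define $K_{d'}$ in the same way. By \eqref{Sgamma}
and Lemma \ref{split}, we have $S_\gamma K_d\subset K_{d'}$ for all $\gamma$.
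Taking $\gamma=0$ and exchanging the two directions, we get $K_d=K_{d'}$. So
$K_d=\omega(P')$ for a subobject $P'$, by Corollary \ref{ff}.

By Lemma \ref{split}, the kernel of $w_*$ is $\sL(P')_{\theta_0}$. By
Lemma \ref{Borel}, it contains $v$. So $v$ maps to zero in
$\sL(P/P')_{\theta_0}$, and hence in $H_\Be(P/P')$. Lemma \ref{Borel} also shows
that $w$ has zero periods on $M(P')$. Since the period matrix of $P'$ is
invertible, $w$ restricts to zero.

(2) After clearing denominators, an element of $\sO(\mathcal T)$ is a finite sum
of matrix coefficients $w_j\otimes v_j$, with $w_j\in H_\dR(Q_j)$,
$v_j\in H_\Be(Q_j)$ and $Q_j\in\langle P\rangle$. This sum is a single matrix
coefficient $w\otimes v$ of $Q=\bigoplus Q_j$. If its period vanishes, take
$Q'\subset Q$ as in (1). By functoriality, $w\otimes v=w_{|Q'}\otimes v=0$.
\end{proof}

\subsection{Differential relations}
Derivatives of periods are again periods, of a perverse sheaf which is not
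semisimple. The Lie algebra argument below follows the pattern of \cite{Ca,HS}.

\begin{theorem}\label{differential}
Under Assumption \ref{Assume}, let $P$ be semisimple and put $G=G(P)$. Then
\[
\trdeg_FF(\Pi,\Pi',\dots,\Pi^{(n)})=\dim G+n\dim[G^\circ,G^\circ]
\qquad(n\geq0).
\]
\end{theorem}
\begin{proof}
Put $D_n=\C[\epsilon]/(\epsilon^{n+1})$. Let $J_n\subset\sO_A\otimes D_n$ be the
local system of $D_n$-modules generated by the branches of $e^{-\epsilon f}$.
Set $P_n=P\otimes J_n$, which has the same microsupport as $P$. Its de Rham
complex is obtained from that of $P$ by the base change $s\mapsto s+\epsilon$.
The classes $\epsilon^kw_i(s+\epsilon)$ and $\epsilon^ke^{-\epsilon f}v_j$ give
bases on the two sides, and their periods are the coefficients of
$\Pi(s+\epsilon)$ modulo $\epsilon^{n+1}$. By Theorem \ref{period}, the
transcendence degree equals the dimension of $G_n=G(P_n)$.

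Evaluating sections of $J_n$ at the critical points identifies $\omega(P_n)$
with $\omega(P)\otimes D_n$. Multiply \eqref{Sgamma} by
$e^{-\epsilon(f-f(y))}$. This shows that the Stokes automorphism of $P_n$ is
\[
\sum_\gamma S_\gamma\,e^{-\epsilon f(\gamma)}u^\gamma .
\]
It is the image of $S$ under a homomorphism of $\C$-algebras
$\sB\to\sB\otimes D_n$. Hence $G_n\subset\St(P)(D_n)\cdot T(P)$ by
Theorem \ref{density}. Let $\mathfrak s$ be the Lie algebra of the semisimple
group $\St(P)=[G^\circ,G^\circ]$. Since $P_{n-1}$ is a quotient of $P_n$, the
map $G_n\to G_{n-1}$ is surjective. Its kernel is the vector group
$\epsilon^n\mathfrak k_n$ for a $G$-stable subspace
$\mathfrak k_n\subset\mathfrak s$. We must show $\mathfrak k_n=\mathfrak s$.
Since $[\mathfrak k_1,\mathfrak k_{n-1}]\subset\mathfrak k_n$ and
$[\mathfrak s,\mathfrak s]=\mathfrak s$, it suffices to treat $n=1$.

Suppose that $\mathfrak k_1\neq\mathfrak s$. Let $\mathfrak q$ be an irreducible
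$G$-submodule of the complementary ideal, and let $Q$ be the simple perverse
sheaf with $\omega(Q)=\mathfrak q$. As $\dim\mathfrak q\geq3$, it is not a
skyscraper sheaf. By Theorem \ref{density} and the formula above,
$G(Q\otimes J_1)$ is the image of $G_1$ in
$\mathrm{GL}(\mathfrak q\otimes D_1)$. The subgroup $\epsilon\mathfrak k_1$ acts
trivially there. So this image is a quotient of $G$, and it is reductive. Hence
the sequence
\[
0\longrightarrow Q\longrightarrow Q\otimes J_1\longrightarrow Q\longrightarrow0
\]
splits in $\mathsf P_\Gamma$. It has no negligible constituent, so it splits as
a sequence of perverse sheaves.

On a smooth dense open subset $U$ of its support, $Q$ is a shifted local system
$\mathcal V\neq0$, and $\dim U>0$. The class of the extension in
$H^1(U,\mathcal{E}nd\,\mathcal V)$ is $\pm[\eta]\otimes\mathrm{id}$. Taking the
trace, we get $[\eta]=0$ in $H^1(U,\C)$. But $\eta_{|U}\neq0$ by non-degeneracy,
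and it extends holomorphically to a smooth projective compactification
$\overline U$. Its class is non-zero in $H^1(\overline U,\C)$, which injects
into $H^1(U,\C)$. This is a contradiction.
\end{proof}

\begin{corollary}\label{Holder}
Under Assumption \ref{Assume}, let $P$ be semisimple without skyscraper
summands. Then no non-zero period $\langle w,v\rangle$ of $P$ satisfies an
algebraic differential equation over $F$.
\end{corollary}
\begin{proof}
Let $\mathcal T\to\mathcal T_1$ be the quotient torsor defined by the skyscraper
sheaves in $\langle P\rangle$. Its function field $F_1$ is generated over $F$ by
exponentials $e^{-c/z}$, so it is a differential field. The geometric fibers are
isomorphic to the connected group $\St(P)$. Hence $F_1$ is algebraically closed
in $F(\Pi)$, and $\sO(\mathcal T)\cap F_1=\sO(\mathcal T_1)$. Matrix
coefficients of distinct simple objects are independent, so a non-zero period of
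$P$ is not in $\sO(\mathcal T_1)$. It therefore belongs to a transcendence basis
$\varphi_1,\dots,\varphi_m$ of $F(\Pi)$ over $F_1$, where $m=\dim\St(P)$. By
Theorem \ref{differential}, all the derivatives $\varphi_i^{(k)}$ are
algebraically independent over $F_1$.
\end{proof}

The hypothesis on $P$ holds for $P_X$ whenever $a$ is finite, in particular for
curves.

\subsection{A Torelli theorem}
Let $(X,\alpha)$ be defined over $\Qbar$, with $a$ normalized at an algebraic
point. Its \emph{numerical Stokes data} consist of the subgroup $L\subset\C$,
the space $\omega(X,\alpha)$ graded by the critical values in $\C/L$, and the
formal series $\sum S_\gamma e^{-f(\gamma)/z}$. These data make no reference to
$A$.

\begin{corollary}\label{Torelli}
Let $(X,\alpha)$ and $(X',\alpha')$ be defined over $\Qbar$. Assume that $a$ and
$a'$ are embeddings and that $\alpha$ has a zero. If the numerical Stokes data
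are isomorphic for one pair $d<d'<d+\pi$ which is generic for both, then
$(X,\alpha)\simeq(X',\alpha')$.
\end{corollary}
\begin{proof}
Both $f$ and $f'$ map their lattices bijectively onto $L$. Hence
$\Lambda''=\{(\gamma,\gamma')\in\Lambda\times\Lambda'\mid
f(\gamma)=f'(\gamma')\}$ is the graph of an isomorphism. Let
$B\subset A\times A'$ be the largest abelian subvariety on which $\eta-\eta'$
vanishes. Its lattice is contained in $\Lambda''$, and equals $\Lambda''$ by
W\"ustholz's theorem. So $B$ is the graph of an isomorphism
$(A,\eta)\simeq(A',\eta')$, which is defined over $\Qbar$.

Identify the two, and let $\Gamma$ be generated by $\Lambda$ and both sets of
critical points. By Lemma \ref{holds}, $f$ is injective on $\Gamma$. So the
given isomorphism is graded by $\Gamma/\Lambda$ and commutes with every
$S_\gamma$. By Corollary \ref{ff}, the simple perverse sheaves $\C_X[\dim X]$
and $\C_{X'}[\dim X']$ are isomorphic in $\mathsf P_\Gamma$. They are not
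negligible, since the zeros of $\alpha$ are isolated and there is at least one.
Hence they are isomorphic, and $X=X'$ in $A$.
\end{proof}

\subsection{Examples}
Let $(X,\alpha)$ be defined over $\Qbar$, with $\alpha$ non-degenerate on the
Albanese variety. This is automatic if the latter is simple. Translating $X$ in
$A$ does not change $[G^\circ,G^\circ]$.

Let $X$ be a curve of genus $g\geq2$. By \cite[Theorem 6.1]{KW2}, the Stokes
group of every sector is $\mathrm{Sp}_{2g-2}$ if $X$ is hyperelliptic, and
$\mathrm{SL}_{2g-2}$ otherwise. The periods have differential transcendence
degree $(g-1)(2g-1)$ and $(2g-2)^2-1$ over $F$, respectively.

Let $X$ be the Fano surface of lines on a smooth cubic threefold. Then $\Pi$ is
a $27\times27$ matrix. By \cite{Kr1}, the Stokes group is the exceptional group
$E_6$, and the differential transcendence degree is $78$.

\appendix
\section{A rationality lemma}\label{App}
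The following lemma is in the spirit of the theorems of Hironaka--Matsumura
\cite{HM} on formal meromorphic functions. The geometric picture behind it is
the wheel of projective lines of \cite{KoSo2}.

\begin{lemma}\label{rational}
Let $d<d'<d+\pi$. Let $b,c\in\sA(\II_d)$ and $b',c'\in\sA(\II_{d'})$. Assume
that $\nu_\theta(b)=\nu_\theta(b')<\infty$ on $\II_d\cap\II_{d'}$ and that
$c/b=c'/b'$. Then $c/b\in\C(\Lambda)$.
\end{lemma}
\begin{proof}
Choose relatively compact open arcs $J\subset\II_d$ and $J'\subset\II_{d'}$
which meet and whose union has length greater than $\pi$. Fix $\kappa>0$. We say
that a pair of series $(p,p')$ has \emph{size at most $r$} if
\[
\|\gamma\|\leq\kappa\,\xi_\theta(\gamma)+r
\]
for all $\gamma$ in the support of $p$ and $\theta\in J$, and for all $\gamma$
in the support of $p'$ and $\theta\in J'$. Sizes add under products. By
admissibility, we can choose $\kappa$ so that the two given pairs have finite
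size.

Let $\mathcal F$ be the set of all fractions $\varphi=c/b=c'/b'$, where now
$(b,b')$ and $(c,c')$ are arbitrary pairs of finite size with
$\nu_\theta(b)=\nu_\theta(b')<\infty$ on $J\cap J'$. This is a subfield of the
fraction field of $\sA(J\cap J')$, and it contains $\C(\Lambda)$. We show that
$\mathcal F=\C(\Lambda)$.

\emph{A maximum principle.} Let $(p,p')\neq0$ have size at most $r$, with
$\nu_\theta(p)=\nu_\theta(p')$ on $J\cap J'$. The two valuations glue to a
locally concave function on $J\cup J'$. By Lemma \ref{concave}(1), it is
non-positive somewhere. So $p$ or $p'$ has a non-zero coefficient with
$\|\gamma\|\leq r$.

\emph{The degree is finite.} Let $m(r)$ be the number of $\gamma\in\Lambda$ with
$\|\gamma\|\leq r$, which is asymptotic to a constant times $r^{2g}$. Put
$\kappa'=1+\kappa\|f\|$, and fix $n$ with $n+1>2(\kappa')^{2g}$. Let
$\varphi\in\mathcal F$ be given by pairs of size at most $r_0$. Take
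$q_0,\dots,q_n\in\C[\Lambda]$ with exponents of norm at most $r$, and put
\[
p=\sum_{i=0}^nq_ic^ib^{n-i},\qquad p'=\sum_{i=0}^nq_i(c')^i(b')^{n-i}.
\]
This pair has size at most $r'=\kappa'r+nr_0$. The two valuations agree on
$J\cap J'$, because $p/b^n=p'/(b')^n$. The $q_i$ involve $(n+1)m(r)$ unknowns.
The vanishing of the coefficients of $p$ and $p'$ with $\|\gamma\|\leq r'$
imposes $2m(r')$ linear conditions. For large $r$ there is a non-zero solution,
and the maximum principle gives $p=0$. Thus every $\varphi\in\mathcal F$ has
degree at most $n$ over $\C(\Lambda)$. By the primitive element theorem,
$\mathcal F$ is a finite extension of $\C(\Lambda)$.

\emph{The extension is trivial.} Each point $\chi$ of the torus
$\Hom(\Lambda,\C^*)$ acts on series by $u^\gamma\mapsto\chi(\gamma)u^\gamma$.
This preserves supports, so it preserves $\mathcal F$. Hence the branch locus of
the normalization of the torus in $\mathcal F$ is invariant under all
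translations, and it is empty. A connected finite \'etale covering of a torus is
an isogeny. So $\mathcal F$ is generated over $\C(\Lambda)$ by elements
$\varphi=c/b$ with $\varphi^k=u^\gamma$ for some $k\geq1$ and
$\gamma\in\Lambda$. Taking initial forms in $c^k=u^\gamma b^k$, we see that
$u^\gamma$ is a $k$-th power in $\C(\Lambda)$. Hence $\varphi\in\C(\Lambda)$.
\end{proof}

\end{document}
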